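\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Rational points near degenerate hypersurfaces and uniform dimension growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the number of rational points of denominator at most $Q$ within $\delta/Q$ of a smooth hypersurface in $\R^n$, with no assumption on its curvature. It is shown that once the points on $O(Q^{\epsilon})$ rational hyperplanes are removed, only $O(Q^{\epsilon}(\delta Q^n+Q^{n-1}))$ remain. If the part of the hypersurface within $\eta$ of any hyperplane has measure $O(\eta^g)$, the full count exceeds this by $O(Q^{n+\epsilon}(\delta/Q)^g)$, and none of the three terms can be omitted. In particular the upper bound of Huang holds, up to $Q^\epsilon$, when just one principal curvature is nonzero. The same method proves Heath-Brown's uniform dimension growth conjecture in every degree, including degree three. We also obtain dimension growth for all smooth manifolds of finite type, and the Hausdorff dimension of the $\tau$-approximable points on any hypersurface of finite type for $1/n\le\tau<1$.
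\end{abstract}

\section{Background and Theorem Statements}

\subsection{Rational points near hypersurfaces}

Throughout, $n\ge 2$ and $m=n-1$. Let $I\subset\R^m$ be a closed cube of side at most $1$, and let $f$ be a smooth real function on a neighborhood of $I$. We write vectors of $\R^{n+1}$ as $(q,\ba,b)$ with $\ba\in\R^m$. For $Q\ge2$ and $\delta\ge0$, the rational points near the graph of $f$ are described by
$$\cR(f,I,Q,\delta)=\{(q,\ba,b)\in\Z^{n+1}:\ 1\le q\le Q,\ \ \ba/q\in I,\ \ |qf(\ba/q)-b|\le\delta\}\eqno(1.1)$$
Let $N(Q,\delta)$ be the cardinality of this set. When the graph has nonvanishing Gaussian curvature, Huang [Hu] proved that
$$N(Q,\delta)\le C_\epsilon(\delta Q^n+Q^{n-1+\epsilon})\eqno(1.2)$$
This can fail on a degenerate hypersurface, since a rational hyperplane having high order contact with the graph carries many nearby rational points. We will show that such hyperplanes are the only obstruction.

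A subspace of $\R^{n+1}$ is called \emph{rational} if it is spanned by integer vectors, and a \emph{rational hyperplane} is such a subspace of dimension $n$. For an affine function $\ell$ on $\R^m$ put $E(\ell,\eta)=\{x\in I:|f(x)-\ell(x)|\le\eta\}$. We measure flatness by an index $g>0$ for which
$$|E(\ell,\eta)|\le C_f\,\eta^g\qquad\hbox{for all affine $\ell$ and all $\eta>0$}\eqno(1.3)$$

\begin{theorem} Let $\epsilon>0$. There are constants $C,c'>0$, independent of $Q\ge2$ and $0\le\delta\le1$, for which the following hold.

\noindent{\bf a)} For any smooth $f$, one can find at most $CQ^\epsilon$ rational hyperplanes whose union contains all but at most $CQ^\epsilon(\delta Q^n+Q^{n-1})$ elements of $\cR(f,I,Q,\delta)$.

\noindent{\bf b)} If $(1.3)$ holds, then
$$N(Q,\delta)\le CQ^\epsilon\big(\delta Q^n+Q^{n-1}+Q^n(\delta/Q)^g\big)\eqno(1.4)$$

\noindent{\bf c)} If some $\ell$ with rational coefficients satisfies $|E(\ell,\eta)|\ge c\eta^g$ for $0<\eta\le1$, where $c>0$, then $N(Q,\delta)\ge c'Q^n(\delta/Q)^g-CQ^{n-1+\epsilon}$.
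\end{theorem}

Part c) shows that the last term of $(1.4)$ is needed, and so are the other two. The average of $N(Q,\delta)$ over the functions $f+t$, $0\le t\le1$, is comparable to $\delta Q^n$ for large $Q$. For $f(x)=x_1^2$ on $[0,1]^m$, the vectors with $(q,a_1,b)=(s^2,st,t^2)$ already give $N(Q,0)\ge cQ^{n-1}$.

\medskip
\noindent{\bf The curvature condition.}

The last term of $(1.4)$ is at most the geometric mean of the first two when $g\ge\frac12$. Condition $(1.3)$ holds with $g=\frac12$ if $\partial_e^2f\ne0$ on $I$ for one direction $e$. So a single nonvanishing principal curvature gives $(1.2)$ up to a factor $Q^\epsilon$, in every dimension. Our bounds always carry this factor, and unlike [Hu] we obtain no asymptotic formula.

\medskip
\noindent{\bf Global extensions.}

A compact hypersurface is a finite union of graphs, after permuting coordinates, so Theorem 1.1 applies to it. Consequences for manifolds of any codimension and for metric Diophantine approximation are given in section 5.

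\subsection{Uniform dimension growth.}

The constants in our argument depend on the hypersurface only through bounds on derivatives. For real algebraic hypersurfaces these can be controlled in terms of the degree, which leads to the following.

\begin{theorem} Let $F(X_0,\dots,X_n)$ be a nonzero form of degree $D$ with real coefficients, not divisible by any linear form with rational coefficients. Then for all $\epsilon>0$ and $Q\ge2$,
$$\#\{X\in\Z^{n+1}:\ F(X)=0,\ \max_i|X_i|\le Q\}\le C_{n,D,\epsilon}\,Q^{n-1+\epsilon}\eqno(1.5)$$
The constant does not depend on the coefficients of $F$.
\end{theorem}

For irreducible forms of degree at least two, $(1.5)$ is the uniform dimension growth conjecture of Heath-Brown [HB]. By the projection argument of [BrHS], it implies that every integral projective variety $X\subset\mathbb P^N_{\mathbb Q}$ of positive dimension and degree $D\ge2$ has $O_{N,D,\epsilon}(Q^{\dim X+\epsilon})$ rational points of height at most $Q$. The new case is $D=3$, although the proof treats all degrees together and does not use the determinant method.

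\subsection{Some history.}

For plane curves of nonvanishing curvature, bounds of the strength of $(1.2)$ are due to Huxley [Hx] and to Vaughan and Velani [VV]. Beresnevich [B] proved the expected lower bound near analytic nondegenerate manifolds. Huang [Hu] obtained $(1.2)$ by an iteration between a hypersurface and its dual, which uses the nonvanishing of the Gaussian curvature. He also proposed that dimension growth should hold for smooth manifolds under a suitable curvature condition.

Srivastava and Technau [SrT] treated graphs of homogeneous functions whose curvature degenerates at an isolated point, and found in that setting the additional term appearing in $(1.4)$. For general nondegenerate manifolds, Beresnevich and Yang [BY] and Schindler, Srivastava and Technau [ScST] used lattices attached to the points of the manifold, together with the nondivergence estimates originating in [KM]. Their results cover much smaller ranges of $\delta$ than the range $\delta\ge Q^{-1}$ of $(1.2)$. To our knowledge the sharp exponents were not previously known for general hypersurfaces with vanishing Gaussian curvature, even for analytic surfaces in $\R^3$.

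As for $(1.5)$, Heath-Brown [HB] proved it for $D=2$ and for $n\le3$. It was proved for $D\ge6$ in [BrHS] and for $D\ge4$ by Salberger [Sa2]. For $D=3$, the paper [Sa2] gives the conjectured exponent with a constant depending on $F$. The best uniform bound we know of for general cubics is that of [Sa1], which loses a factor $Q^{1/7}$.

Our index $g$ is modeled on that of Greenblatt's paper [G] on maximal averages over degenerate surfaces. There the surface is cut into pieces on which the relevant derivatives have a fixed size. On each piece only a second derivative Van der Corput lemma is used, and a damping factor compensates for the second derivative being small. The flat part of the surface is paid for by the growth index of a distribution function, so that the governing exponent is $\min(g,\frac12)$. Our counting argument resembles this scheme, with the reciprocal height of a rational hyperplane as the damping factor.

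Two further ideas are borrowed. In place of resolution of singularities we use a decomposition by the size of the second derivatives, similar to one of Oh [O]. In place of oscillatory integrals we use the system of inequalities for sublattices introduced by Eskin, Margulis and Mozes [EMM] for quadratic forms.

\subsection{Determining the index $g$.}

If $\partial_e^kf\ne0$ on $I$ for some direction $e$ and some $k\ge2$, then $(1.3)$ holds with $g=1/k$, by the sublevel set form of Van der Corput's lemma [C].

For a real analytic surface in $\R^3$, a single tangent plane determines the answer locally. Suppose $f$ is not affine, and let $g_0$ be the index of [G] (with $\beta=0$) at a point of the graph. That is, the part of the surface near this point and within $\eta$ of its tangent plane has area of order $\eta^{g_0}$, up to a logarithm. By Theorem 1.2 of [G] with $p=2$, the Fourier transform of the surface measure, localized near the point, decays at every rate $\gamma<\min(g_0,\frac12)$. Majorizing the indicator function of $[-\eta,\eta]$ by a function with Fourier support in $[-1/\eta,1/\eta]$ then gives $(1.3)$ with $g=\gamma$ on a small cube about the point. It follows that $(1.4)$ holds on this cube with $g=g_0$. Part c) applies with $g=g_0$ when the tangent plane is rational.

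\section{The decomposition lemmas and some consequences.}

We write $A\lesssim B$ for $A\le CB$. A semialgebraic set has \emph{bounded complexity} if the number and degrees of the polynomials defining it are bounded, whatever their coefficients. Projections, boundaries, derivatives of semialgebraic functions and $C^r$ cell decompositions preserve this property [vdD]. We use two known facts.

\begin{lemma} {\rm([YC], Chapter 5)} Let $Y$ be a semialgebraic set of bounded complexity and dimension at most $j$, contained in a cube of side $\rho_0$. For $\rho\le\rho_0$, $Y$ meets $O((\rho_0/\rho)^j)$ cubes of any grid of side $\rho$.
\end{lemma}

\begin{lemma} {\rm(Yomdin [Y]; see also [YC], Chapter 1)} Let $G$ be a polynomial of degree at most $D$ on $\R^m$, let $P_0$ be a cube of side $\rho_0$, and let $\kappa>0$. The values taken by $G$ on $\{x\in P_0:|\nabla G(x)|\le\kappa\}$ can be covered by $C_{m,D}$ intervals of length $\kappa\rho_0$.
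\end{lemma}

The next lemma is our main decomposition. Here $\|\cdot\|$ is the operator norm, and the constants depend on $m$, $D$, $A$ and $K$.

\begin{lemma} Let $f$ be a polynomial of degree at most $D$ with $|\nabla f|\le A$ on a cube $P_0$ of side $\rho_0$. Let $K\ge2$ and $0<\eta\le\rho_0$. Then $P_0$ is a union of nonoverlapping dyadic subcubes $P$ with the following properties, where $\rho$ is the side of $P$ and
$$\kappa=\max\big(\sup_P\|\nabla^2f\|,\ \eta\rho^{-2}\big)\eqno(2.1)$$

\noindent{\bf a)} $\rho\gtrsim(\eta\rho_0)^{1/2}$ and $\kappa\lesssim\rho_0^{-1}$.

\noindent{\bf b)} If $\kappa\rho^2>\eta$, then $\|\nabla^2f(x)-\nabla^2f(x')\|\le K^{-2}\kappa$ for all $x,x'\in P$.

\noindent{\bf c)} There are $O((\rho_0/\rho)^{m-1})$ cubes of each side $\rho$.
\end{lemma}

\noindent{\bf Proof.} Starting from $P_0$, bisect every cube for which b) fails. Markov's inequality gives $\|\nabla^2f\|\lesssim\rho_0^{-1}$ on $P_0$. A bisected cube has $\rho^2\sup\|\nabla^2f\|>\eta$, and hence $\rho\gtrsim(\eta\rho_0)^{1/2}$. So the process ends and a) holds.

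For c) it suffices to count the bisected cubes $P$ of side $\rho$. On such a cube, some entry $G$ of $\nabla^2f$ is nonconstant and has oscillation at least $c\sup_P|G|$. Thus $\sup_P|\partial_jG|\gtrsim\rho^{-1}\sup_P|G|$ for some $j$. By Markov's inequality applied to $\partial_jG$, a fixed proportion of $P$ lies in the set where $\partial_jG\ne0$ and $|\partial_jG|\ge c'\rho^{-1}|G|$. On a line parallel to the $x_j$ axis, every point of this set is within $D\rho/c'$ of a complex root of the restriction of $G$. Its intersection with $P_0$ therefore has measure $O(\rho\rho_0^{m-1})$. Adding over $G$ and $j$ and dividing by $\rho^m$ gives c).

\medskip
For Theorem 1.2 we need a known decomposition, going back to Gromov [Gr] and to Kurdyka and Paw\l ucki [KP]. We include the proof to make the uniformity clear.

\begin{lemma} Let $Z\subset[-1,1]^n$ be semialgebraic, of bounded complexity and dimension at most $m$, and let $r\ge2$. Then $Z$ is the union of a set of dimension less than $m$ and boundedly many sets, each of which is, after a permutation of coordinates, the graph of a $C^r$ function $f$ on an open set $\Omega\subset(-1,1)^m$ with
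$$|\partial^\alpha f(x)|\lesssim{\rm dist}(x,\partial\Omega)^{1-|\alpha|}\qquad(1\le|\alpha|\le r)\eqno(2.2)$$
All these sets are semialgebraic of bounded complexity.
\end{lemma}

\noindent{\bf Proof.} We discard sets of dimension less than $m$ as they arise. Then $Z$ is a $C^{r+1}$ hypersurface. Divide it according to which coordinate of the normal has the largest modulus, and apply cell decomposition with that coordinate last. The cells of dimension $m$ are graphs of $C^{r+1}$ functions with $|\partial_if|\le1$.

Choose finitely many unit vectors $e$ so that for each $k\le r$ the operators $\partial_e^k$ span the derivatives of order $k$. Subdivide so that each $\partial_e^k\partial_if$, $k\le r$, is positive, negative or identically zero on each cell $\Omega$. If $|\psi|\le B$ on $[-d,d]$ and $\psi'$ is monotone and does not change sign, then $|\psi'|\le4B/d$ on $[-d/2,d/2]$. Apply this repeatedly, starting from $\psi(t)=\partial_if(x+te)$ with $d=\frac12{\rm dist}(x,\partial\Omega)$. We get $|\partial_e^k\partial_if(x)|\lesssim d^{-k}$ for $k<r$, which gives $(2.2)$.

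\begin{lemma} Let $f$ be smooth and let $B,\epsilon>0$. For $1\le q\le Q$, $\eta\ge Q^{-B}$ and any affine $\ell$,
$$q^m|E(\ell,\eta/2)|-CQ^{m-1+\epsilon}\ \le\ \#\{\ba\in\Z^m:\ba/q\in E(\ell,\eta)\}\ \le\ q^m|E(\ell,2\eta)|+CQ^{m-1+\epsilon}$$
where $C$ depends only on $f$, $I$, $B$ and $\epsilon$.
\end{lemma}

\noindent{\bf Proof.} We may assume $Q$ is large. Partition $I$ into $O(Q^\epsilon)$ cubes of side about $Q^{-\epsilon/m}$. On each, $f$ is within $\eta/4$ of a Taylor polynomial $\tilde f$ whose degree depends only on $m$, $B$ and $\epsilon$. The part of $E(\ell,\eta)$ in the cube lies between the sets where $|\tilde f-\ell|\le3\eta/4$ and where $|\tilde f-\ell|\le5\eta/4$, and these lie between $E(\ell,\eta/2)$ and $E(\ell,2\eta)$. By Lemma 2.1 applied to its boundary, each such set $Y$ contains $q^m|Y|+O(q^{m-1})$ points of $q^{-1}\Z^m$. Adding over the cubes proves the lemma.

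\section{Preliminary lemmas and an overview of the proofs of Theorems 1.1 and 1.2.}

\subsection{Preliminary lemmas}

Let $T$ be an invertible linear map of $\R^{n+1}$. We use the same letter for its action on the exterior powers, which carry their Euclidean norms. For a rational subspace $V$, let $w_V$ be the wedge product of a basis of $V\cap\Z^{n+1}$, and put $d_T(V)=|Tw_V|$. This is the covolume of $T(V\cap\Z^{n+1})$ in $TV$. We set $d_T(\{0\})=1$.

\begin{lemma}
\

\noindent{\bf a)} For rational $V$ and $W$ one has $d_T(V\cap W)\,d_T(V+W)\le d_T(V)\,d_T(W)$.

\noindent{\bf b)} If a set of integer vectors $v$ with $|Tv|\le B$ spans $V$, then it has at most $C_{n,B}\,d_T(V)^{-1}$ elements.

\noindent{\bf c)} If $V=\xi^\perp$ with $\xi\in\Z^{n+1}$ primitive, then $d_T(V)=|\det T|\,|(T^{-1})^t\xi|$.
\end{lemma}

\noindent{\bf Proof.} Part a) is Lemma 5.6 of [EMM]. In b), the lattice $T(V\cap\Z^{n+1})$ has $\dim V$ independent vectors of length at most $B$, so its Voronoi cell has diameter $O(B)$. The cells about the given points are disjoint, have volume $d_T(V)$, and lie in a ball of radius $O(B)$. Part c) is the cofactor formula, since $w_V$ corresponds to $\pm\xi$ under the Hodge star.

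\medskip
For a symmetric $m\times m$ matrix $M$ and $y\in\R^m$, define linear maps of $\R^{n+1}$ by
$$Y_y(q,\ba,b)=(0,\,-qy,\,-My\cdot\ba)\qquad\qquad\Delta_K(q,\ba,b)=(K^{-1}q,\ \ba,\ Kb)$$
$$u_y(q,\ba,b)=\exp(Y_y)(q,\ba,b)=\big(q,\ \ba-qy,\ b-My\cdot\ba+\textstyle\frac12q\,My\cdot y\big)\eqno(3.1)$$
Since $M$ is symmetric, $u_{y+y'}=u_yu_{y'}$. Also $\Delta_KY_y\Delta_K^{-1}=KY_y$, so that $\Delta_Ku_y=u_{Ky}\Delta_K$. The following is our substitute for the second derivative Van der Corput lemma. It is in the spirit of the estimates of section 5 of [EMM], but requires only one nonzero eigenvalue.

\begin{lemma} Suppose $\frac12\le\|M\|\le1$ and $K\ge2$. For $0\le i\le n+1$ and all nonzero $w\in\bigwedge^i\R^{n+1}$,
$$\int_{[-\frac12,\frac12]^m}{dy\over|\Delta_Ku_yw|}\le{C_n\over|w|}\eqno(3.2)$$
\end{lemma}

\noindent{\bf Proof.} Let $e$ be a unit eigenvector of $M$ whose eigenvalue $\mu$ has $|\mu|\ge\frac12$. Write $y=y_0+te$ with $y_0\perp e$. The maps $u_{y_0}^{\pm1}$ are bounded, so it suffices to bound $\int_{|t|\le\sqrt m}|\Delta_Ku_{te}w|^{-1}dt$ for $|w|=1$.

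Let $Y=Y_e$ act on the exterior algebra as a derivation. Decompose $w=w_-+w_0+w_+$ orthogonally, according to the eigenvalues $K^{-1},1,K$ of $\Delta_K$. Since $Y$ multiplies the eigenvalue by $K$, the three components of $u_{te}w$ are
$$w_-\qquad\qquad w_0+tYw_-\qquad\qquad p(t)=w_++tYw_0+\textstyle\frac12t^2Y^2w_-$$
There is $c=c_n>0$ with $|u_{te}w|\ge2c$ for $|t|\le\sqrt m$. If $|w_-|\le c$, the sum of the last two components has norm at least $c$. As $\Delta_K$ does not shrink these components, we are done in this case.

Suppose $|w_-|>c$. Let $e_0$ and $e_n$ be the unit vectors of the $q$ and $b$ axes, so that $w_-=e_0\wedge\omega$ with $\omega\in\bigwedge^{i-1}\R^m$. We have $Ye_0=-e$, $Y^2e_0=\mu e_n$, $Y\omega=-\mu\,e_n\wedge\iota_e\omega$ and $Y^2\omega=0$, where $\iota_e$ is contraction with $e$. Hence
$$Y^2w_-=\mu\,e_n\wedge(\omega-2e\wedge\iota_e\omega)$$
The map $\omega\mapsto\omega-2e\wedge\iota_e\omega$ is an orthogonal reflection, so $|Y^2w_-|=|\mu||w_-|\ge c/2$. The component of $p(t)$ along $Y^2w_-$ is therefore a quadratic polynomial with leading coefficient at least $c/4$. If $t_1,t_2$ are the real parts of its roots, then
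$$|\Delta_Ku_{te}w|\gtrsim K|p(t)|+K^{-1}|w_-|\gtrsim K\min_j(t-t_j)^2+K^{-1}$$
Since $\int_\R(Kt^2+K^{-1})^{-1}dt=\pi$, the lemma follows.

\subsection{Overview of the proofs.}

Both theorems will be reduced by Taylor approximation to the following statement.

\begin{theorem} Let $f$ be a polynomial of degree at most $D$, and let $P_0$ be a cube of side $\rho_0\le1$ on which $|x|+|f|+|\nabla f|\le A$. Let $Q\ge2$ and $(Q\rho_0)^{-1}\le\delta\le Q\rho_0$. Then there is a set $\cH$ of at most $C\log Q$ rational hyperplanes such that at most $C\delta Q^{n+\epsilon}\rho_0^m$ elements of $\cR(f,P_0,Q,\delta)$ lie outside their union. Here $C$ depends only on $n$, $D$, $A$ and $\epsilon>0$.
\end{theorem}

To describe the proof, take $\rho_0=1$ and $\eta=\delta/Q$. We repeatedly subdivide each cube of Lemma 2.3 by a large fixed factor $K$, until the graph is flat to within $\eta$. The integer vectors above one of the final cubes lie in a box, and Lemma 3.1b) counts them in terms of the subspace they span. We follow the best subspace of each dimension through the subdivisions. Lemma 3.2 controls a fixed subspace at the cost of a constant independent of $K$, and Lemma 3.1a) controls the possibility that the best subspace changes.

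The whole space contributes $\delta Q^n$, and the subspaces of codimension at least two contribute $Q^{n-1}$. Hyperplanes contribute $Q^n(\eta/\kappa)^{1/2}$ divided by their height, which is too large when $\kappa$ and the height are both small. However, Lemma 2.2 shows that for each dyadic value of $\kappa$, only boundedly many hyperplanes of height less than $c\kappa^{-1/2}$ are nearly tangent to the graph where $\|\nabla^2f\|\le\kappa$. These form $\cH$. All the others come with a damping factor $\kappa^{1/2}$, which cancels the loss.

\section{The proofs of Theorems 1.1 and 1.2.}

\subsection{The proof of Theorem 3.3.}

Let $K\ge2$ be an integer, to be chosen in terms of $n$ and $\epsilon$. Constants may depend on $n$, $D$, $A$ and $K$ unless we say otherwise. Put $\eta=\delta/Q$, so that
$$\eta\le\rho_0\qquad\qquad\eta\rho_0\ge Q^{-2}\eqno(4.1)$$
Apply Lemma 2.3. For one of the resulting cubes $P$, with its $\rho$ and $\kappa$, put $\tau=\kappa\rho_0\lesssim1$. Let $k\ge0$ be the least integer with $K^{-2k}\kappa\rho^2\le\eta$, and let $R=K^k$. By $(2.1)$ and $(4.1)$,
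$$\rho(\kappa/\eta)^{1/2}\le R\le K\rho(\kappa/\eta)^{1/2}\lesssim\rho(\eta\rho_0)^{-1/2}\le Q\rho\eqno(4.2)$$

\subsubsection{The lattices attached to the cubes.}

For $0\le j\le k$, let $\mathcal G_j$ be the set of $K^{jm}$ congruent subcubes into which $P$ divides. For $P'\in\mathcal G_j$ with center $x'$ and side $\rho'=K^{-j}\rho$, define
$$T_{P'}(q,\ba,b)=\bigg({q\over Q},\ \ {\ba-qx'\over Q\rho'},\ \ {b-qf(x')-\nabla f(x')\cdot(\ba-qx')\over Q\kappa\rho'^2}\bigg)\eqno(4.3)$$
Write $d_{P'}$ for $d_{T_{P'}}$. For $0\le i\le n+1$ let $\alpha_i(P')$ be the maximum of $d_{P'}(V)^{-1}$ over rational $V$ of dimension $i$. It is attained because the $w_V$ form a discrete set. In particular $\alpha_0(P')=1$ and $\alpha_{n+1}(P')=Q^{n+1}\kappa\rho'^{\,m+2}$.

The map $T_P$ is a linear map with bounded inverse, followed by division of the coordinates by $Q,Q\rho,\dots,Q\rho,Q\kappa\rho^2$. Since $|w_V|\ge1$ and $\kappa\rho^2\lesssim\rho\le1$, we have
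$$\alpha_i(P)\lesssim\rho^{-1}(Q\rho)^i\qquad(0\le i\le n+1)\eqno(4.4)$$

\subsubsection{The exceptional hyperplanes.}

Let $C_0$ be a large constant. We let $\cH$ consist of the rational hyperplanes $V$ such that, for at least one cube $P$ of Lemma 2.3,
$$d_P(V)^{-1}>C_0Q^n\rho^m\tau^{1/2}\eqno(4.5)$$
We claim that $\#\cH\lesssim\log Q$. Put
$$\Gamma(x)=(1,x,f(x))\qquad\qquad\nu(x)=(x\cdot\nabla f(x)-f(x),\,-\nabla f(x),\,1)$$
Then $\nu$ is orthogonal to $\Gamma$ and to each $\partial_j\Gamma$. The columns of $T_P^{-1}$ are $Q\Gamma$, $Q\rho\,\partial_j\Gamma$ and $Q\kappa\rho^2e_n$, evaluated at the center $x_P$ of $P$. Write $V=\xi^\perp$ with $\xi=(\xi_0,\dots,\xi_n)$ primitive. By Lemma 3.1c), condition $(4.5)$ implies that each of $|\xi\cdot\Gamma|$, $\rho|\xi\cdot\partial_j\Gamma|$ and $\kappa\rho^2|\xi_n|$ is less than $C_0^{-1}\kappa\rho^2\tau^{-1/2}$. We have $\kappa\rho^2\le\kappa\rho\le\tau$, and the vectors $\Gamma$, $\partial_j\Gamma$, $e_n$ form a basis with bounded dual basis. Therefore
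$$|\xi_n|\le C_0^{-1}\tau^{-1/2}\qquad\qquad|\xi-\xi_n\nu(x_P)|\lesssim C_0^{-1}\tau^{1/2}\eqno(4.6)$$

Now fix a power of two $\tau_0$ and consider the cubes with $\tau_0/2<\tau\le\tau_0$. At their centers each coordinate of $\nu$ has gradient $O(\tau_0/\rho_0)$. By Lemma 2.2, the points $\nu(x_P)$ lie in boundedly many balls of radius $O(\tau_0)$, whose centers are bounded. If $\nu(x_P)$ is in the ball with center $\nu_0$, then $(4.6)$ gives $|\xi-\xi_n\nu_0|\lesssim C_0^{-1}\tau_0^{1/2}$. Two vectors $\xi,\xi'$ associated with the same ball thus satisfy
$$|\xi\wedge\xi'|\lesssim C_0^{-2}(1+\tau_0)\lesssim C_0^{-2}$$
For $C_0$ large the integer vector $\xi\wedge\xi'$ must vanish, so each ball accounts for at most one hyperplane. Finally $Q^{-2}\le\eta/\rho_0\le\tau\lesssim1$, so there are $O(\log Q)$ values of $\tau_0$. This proves the claim.

From now on $P$ is fixed. For $P'\in\mathcal G_j$, let $\beta(P')$ be the maximum of $d_{P'}(V)^{-1}$ over the rational hyperplanes not in $\cH$. By the definition of $\cH$,
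$$\beta(P)\lesssim Q^n\rho^m\tau^{1/2}\eqno(4.7)$$

\subsubsection{Passing from one generation to the next.}

Suppose $k\ge1$. Then $\kappa\rho^2>\eta$ and Lemma 2.3b) applies, so $M=\kappa^{-1}\nabla^2f(x_P)$ satisfies $\frac12\le\|M\|\le1$. Fix $P'\in\mathcal G_j$ with $j<k$, and put
$$\phi(y)={f(x'+\rho'y)-f(x')-\rho'\nabla f(x')\cdot y\over\kappa\rho'^2}\qquad\qquad y\in[-\textstyle\frac12,\frac12]^m$$
Let $P''\in\mathcal G_{j+1}$ be a subcube of $P'$, with center $x'+\rho'y$. Substituting in $(4.3)$ gives $T_{P''}=K\Delta_KU_yT_{P'}$, where
$$U_y(q,\ba,b)=\big(q,\ \ba-qy,\ b-q\phi(y)-\nabla\phi(y)\cdot(\ba-qy)\big)$$
Let $\psi(y)=\phi(y)-\frac12My\cdot y$. It vanishes to second order at $0$ and $\|\nabla^2\psi\|\le K^{-2}$, so $|\psi|+|\nabla\psi|\le C_nK^{-2}$. The map $U_y$ is $u_y$ followed by the shear $b\mapsto b-\psi(y)q-\nabla\psi(y)\cdot\ba$. Conjugation by $\Delta_K$ multiplies the coefficients of this shear by $K^2$ and $K$, and so leaves them bounded in terms of $n$.

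If $\dim V=i$, it follows that $d_{P''}(V)$ is comparable to $K^i|\Delta_Ku_yT_{P'}w_V|$, with constants depending only on $n$. The identity $\Delta_Ku_{y+z}=u_{Kz}\Delta_Ku_y$ shows that this remains true when $y$ is replaced by any point of the cube of side $1/K$ about it. Lemma 3.2 now gives
$$\sum_{P''\subset P'}d_{P''}(V)^{-1}\le C_1K^{m-i}\,d_{P'}(V)^{-1}\eqno(4.8)$$
Here $C_1\ge1$ \emph{depends only on $n$}.

Let $V_0$ be a subspace attaining $\alpha_i(P')$. Any other rational $V$ of dimension $i$ has $\dim(V+V_0)=i+l$ and $\dim(V\cap V_0)=i-l$ for some $l\ge1$. By Lemma 3.1a),
$$d_{P'}(V)^{-2}\le d_{P'}(V)^{-1}d_{P'}(V_0)^{-1}\le\alpha_{i+l}(P')\,\alpha_{i-l}(P')$$
We use $(4.8)$ for $V_0$, and for all other $V$ we use only that $d_{P''}(V)\gtrsim d_{P'}(V)$. The result is
$$\sum_{P''\subset P'}\alpha_i(P'')\le C_1K^{m-i}\alpha_i(P')+C\sum_{l}\big(\alpha_{i+l}(P')\,\alpha_{i-l}(P')\big)^{1/2}\eqno(4.9)$$
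The last sum is over $1\le l\le\min(i,n+1-i)$. The same argument can be applied to the hyperplanes not in $\cH$, with $V_0$ attaining $\beta(P')$. Two distinct hyperplanes span $\R^{n+1}$ and meet in dimension $m$, so we get
$$\sum_{P''\subset P'}\beta(P'')\le C_1K^{-1}\beta(P')+C\big(\alpha_{n+1}(P')\,\alpha_m(P')\big)^{1/2}\eqno(4.10)$$

\subsubsection{Iterating the inequalities.}

For $0\le j\le k$ define
$$S_i(j)=K^{(i-m)j}\sum_{P'\in\mathcal G_j}\alpha_i(P')\qquad\qquad B(j)=K^j\sum_{P'\in\mathcal G_j}\beta(P')$$
Adding $(4.9)$ and $(4.10)$ over $P'$ and applying the Cauchy--Schwarz inequality, we obtain for $j<k$
$$S_i(j+1)\le C_1S_i(j)+C_2\sum_l\big(S_{i+l}(j)S_{i-l}(j)\big)^{1/2}\eqno(4.11)$$
$$B(j+1)\le C_1B(j)+C_2\big(S_{n+1}(j)S_m(j)\big)^{1/2}\eqno(4.12)$$
where $C_2\ge1$ may depend on $K$. Let $L=nC_2$, and let $C_3$ be the constant in $(4.4)$. We claim that
$$S_i(j)\le C_3(2C_1)^jL^{i(n+1-i)}\rho^{-1}(Q\rho)^i\eqno(4.13)$$
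For $j=0$ this follows from $(4.4)$. Suppose it holds for $j$ and all $i$. The geometric mean of the right-hand sides for $i+l$ and $i-l$ is $L^{-l^2}$ times the right-hand side for $i$. So $(4.11)$ gives the same bound for $S_i(j+1)$, multiplied by $C_1+nC_2/L\le2C_1$. This proves $(4.13)$.

Next, $S_{n+1}(j)=Q^{n+1}\kappa\rho^{m+2}$ exactly. Together with $(4.13)$ for $i=m$, and $\kappa\rho\le\tau$, this gives
$$S_{n+1}(j)S_m(j)\lesssim(2C_1)^jQ^{2n}\rho^{2m}\tau$$
Inserting this and $(4.7)$ in $(4.12)$, we conclude that
$$B(k)\lesssim(2C_1)^kQ^n\rho^m\tau^{1/2}\eqno(4.14)$$
The bounds $(4.13)$ and $(4.14)$ also hold when $k=0$, by $(4.4)$ and $(4.7)$. We now choose $K$ so that $2C_1\le K^{\epsilon/2}$. Then $(2C_1)^k\le R^{\epsilon/2}\lesssim Q^{\epsilon/2}$ by $(4.2)$.

\subsubsection{The end of the proof of Theorem 3.3.}

Let $P'\in\mathcal G_k$. By $(4.2)$ we have $K^{-2}\eta\le\kappa\rho'^2\le\eta$. Taylor's theorem then shows that every $v=(q,\ba,b)\in\cR(f,P',Q,\delta)$ satisfies $|T_{P'}v|\lesssim1$. Let $V$ be the span of those $v$ which lie on no hyperplane of $\cH$. Then $V\notin\cH$, so by Lemma 3.1b) the number of these vectors is at most a constant times $\beta(P')+\sum_{i\ne n}\alpha_i(P')$. We add this over $P'\in\mathcal G_k$, using $(4.2)$ in each of three cases.

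\noindent{\bf Case 1: $i\le m$.} By $(4.13)$ the contribution is
$$R^{m-i}S_i(k)\lesssim Q^{\epsilon/2}R^{m-i}\rho^{-1}(Q\rho)^i\lesssim Q^{m+\epsilon/2}\rho^{m-1}$$

\noindent{\bf Case 2: hyperplanes.} By $(4.14)$ the contribution is
$$R^{-1}B(k)\lesssim Q^{n+\epsilon/2}\rho^{m-1}(\eta\rho_0)^{1/2}$$
This is where the factor $\tau^{1/2}=(\kappa\rho_0)^{1/2}$ cancels the $\kappa^{-1/2}$ in $R^{-1}$.

\noindent{\bf Case 3: $i=n+1$.} The contribution is $R^{-2}Q^{n+1}\kappa\rho^{m+2}\le Q^{n+1}\eta\rho^m$.

Since $Q^2\eta\rho_0\ge1$ and $\rho\le\rho_0$, all three are $O(Q^{n+1+\epsilon/2}\eta\rho_0\rho^{m-1})$. By Lemma 2.3 there are $O((\rho_0/\rho)^{m-1})$ cubes $P$ of side $\rho$, and $\rho$ takes $O(\log Q)$ values because $\rho\gtrsim1/Q$. The total is $O(Q^{n+1+\epsilon}\eta\rho_0^m)=O(\delta Q^{n+\epsilon}\rho_0^m)$. This completes the proof of Theorem 3.3.

\subsection{The proof of Theorem 1.1.}

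We may assume $Q$ is large. Since $\epsilon$ is arbitrary, it suffices to prove each part with $\epsilon$ replaced by a fixed multiple of itself.

For part a), divide $I$ into $O(Q^{m\epsilon})$ cubes $J$ of side at most $Q^{-\epsilon}$. On each $J$, $f$ is within $Q^{-2}$ of its Taylor polynomial $f_J$ of degree $\lceil3/\epsilon\rceil$. The polynomials $f_J$ and their gradients are uniformly bounded on $I$. Let $\rho_0$ be the side of $I$ and put $\delta'=\delta+(Q\rho_0)^{-1}$. Then $\cR(f,J,Q,\delta)\subset\cR(f_J,I,Q,\delta')$. Applying Theorem 3.3 to each $f_J$ and adding proves part a).

For part b), replacing $g$ by $\min(g,\frac12)$ changes the right-hand side of $(1.4)$ by a bounded factor, and so does increasing $\delta$ to $Q^{1-1/g}$ afterwards if it is smaller. So assume $g\le\frac12$ and $\delta\ge Q^{1-1/g}$. By part a) it suffices to count the elements of $\cR(f,I,Q,\delta)$ on one rational hyperplane.

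If the equation of the hyperplane does not involve $b$, there are $O(Q^m)$ choices of $(q,\ba)$, each with at most three values of $b$. Otherwise the equation is $b=q\ell(\ba/q)$ for an affine $\ell$, and then $\ba/q\in E(\ell,\delta/q)$. By Lemma 2.5 and $(1.3)$ the number of such vectors is at most
$$\sum_{q\le Q}\big(C_fq^m(2\delta/q)^g+CQ^{m-1+\epsilon}\big)\lesssim Q^n(\delta/Q)^g+Q^{n-1+\epsilon}$$
This proves part b).

For part c) we may assume $\delta/Q\ge Q^{-1/g}$, as the statement is trivial otherwise. Let $t$ be a common denominator of the coefficients of $\ell$. If $q'\le Q/t$ and $\ba'/q'\in E(\ell,\delta/Q)$, then $(tq',t\ba',tq'\ell(\ba'/q'))$ belongs to $\cR(f,I,Q,\delta)$. Adding the lower bound of Lemma 2.5 over $q'$ completes the proof.

\subsection{The proof of Theorem 1.2.}

Here constants depend only on $n$, $D$ and $\epsilon<1$, and we may again assume $Q$ is large. By symmetry it suffices to count the zeros with $X_0=q\ge1$ and $|X_i|\le q$. These correspond to points of $q^{-1}\Z^n$ in
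$$Z=\{z\in[-1,1]^n:F(1,z)=0\}$$
Apply Lemma 2.4 to $Z$ with $r=\lceil3/\epsilon\rceil$. By Lemma 2.1, the set of dimension less than $m$ contains $O(q^{m-1})$ points for each $q$, and so contributes $O(Q^m)$. It remains to count the $(q,\ba,b)$ with $\ba/q\in\Omega$ and $b=qf(\ba/q)$, for one of the functions $f$ of the lemma.

Take a Whitney decomposition of $\Omega$ into dyadic cubes whose sides are comparable to their distances from $\partial\Omega$. Since $\dim\partial\Omega<m$, Lemma 2.1 shows that there are $O(\rho^{1-m})$ cubes of side $\rho$. It also shows that the cubes with $\rho<Q^{\epsilon-1}$ can together be covered by $O(Q^{(1-\epsilon)(m-1)})$ cubes of side $Q^{\epsilon-1}$. Each of the latter contains $O(Q^{\epsilon m})$ points $\ba/q$ for given $q\le Q$, so they contribute $O(Q^{m+\epsilon})$ in all.

Divide each remaining Whitney cube into $\lfloor Q^\epsilon\rfloor^m$ cubes $P_0$ of side $\rho_0=\rho/\lfloor Q^\epsilon\rfloor\ge1/Q$. Let $\tilde f$ be the Taylor polynomial of $f$ of degree $r-1$ at the center of $P_0$. By $(2.2)$, on $P_0$ we have $|\tilde f|+|\nabla\tilde f|\lesssim1$ and
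$$|f-\tilde f|\le C\rho^{1-r}\rho_0^r\le Q^{-2}$$
The vectors being counted with $\ba/q\in P_0$ therefore belong to $\cR(\tilde f,P_0,Q,\delta)$ with $\delta=(Q\rho_0)^{-1}$. By Theorem 3.3, all but $O(Q^{m+\epsilon}\rho_0^{m-1})$ of them lie on $O(\log Q)$ rational hyperplanes.

Let $V$ be one of these hyperplanes. By hypothesis $F$ does not vanish identically on $V$, so $\{z\in Z:(1,z)\in V\}$ has dimension less than $m$. So does its projection to $\R^m$, which by Lemma 2.1 meets $O((Q\rho_0)^{m-1})$ cubes of side $1/Q$ in $P_0$. Each of these contains boundedly many points $\ba/q$ for given $q\le Q$, and $b$ is determined by $(q,\ba)$. Hence $V$ contributes $O(Q^m\rho_0^{m-1})$.

Thus each $P_0$ contributes $O(Q^{m+\epsilon}\rho_0^{m-1})$, and each Whitney cube contributes $O(Q^{m+2\epsilon}\rho^{m-1})$. Adding over the $O(\rho^{1-m})$ cubes of each side and the $O(\log Q)$ values of $\rho$ gives $O(Q^{n-1+3\epsilon})$. This concludes the proof of Theorem 1.2.

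\section{Applications to smooth manifolds.}

A smooth submanifold of Euclidean space is of \emph{finite type} if at no point does it have contact of infinite order with its tangent plane. Let $W_n(\tau)$ be the set of $z\in\R^n$ such that $|z-\mathbf p/q|<q^{-1-\tau}$ for infinitely many $(q,\mathbf p)\in\mathbb N\times\Z^n$.

\begin{theorem}
\

\noindent{\bf a)} A compact subset of an $m$-dimensional submanifold of finite type in $\R^N$ contains $O_\epsilon(Q^{m+\epsilon})$ points $\mathbf p/q$ with $\mathbf p\in\Z^N$ and $1\le q\le Q$.

\noindent{\bf b)} If $S\subset\R^n$ is a hypersurface of finite type and $\frac1n\le\tau<1$, then $S\cap W_n(\tau)$ has Hausdorff dimension ${n+1\over\tau+1}-1$.
\end{theorem}

Part a) gives the analogue of dimension growth proposed in [Hu], with finite type as the only curvature condition. Part b) follows from [Hu] when the Gaussian curvature does not vanish. For general nondegenerate manifolds the corresponding formula was obtained in [BY] and [ScST] for $\tau$ near $\frac1n$.

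\medskip
\noindent{\bf Proof.} Near any point, the manifold in part a) is a graph $(x,f_1(x),\dots,f_{N-m}(x))$ after permuting coordinates. On a small cube $I$ we have $\partial_e^kf_j\ne0$ for some $j$, $e$ and $k\ge2$, so $f_j$ satisfies $(1.3)$ with $g=1/k$. Each rational point above $I$ gives an element of $\cR(f_j,I,Q,0)$ and is determined by it. Part a) now follows from $(1.4)$ and compactness.

The lower bound in part b) holds for every $C^2$ hypersurface by [BLVV]. For the upper bound we may assume $S$ is the graph of $f$. The set where $\nabla^2f\ne0$ is covered by the interiors of countably many cubes on which $(1.3)$ holds with $g=\frac12$. Let $x$ be interior to such a cube $I$, and let $(\ba/q,b/q)$ approximate $(x,f(x))$ as in the definition of $W_n(\tau)$, with $Q/2<q\le Q$ and $Q$ large. Then $(q,\ba,b)\in\cR(f,I,Q,CQ^{-\tau})$. By $(1.4)$, the approximations for each dyadic $Q$ are accounted for by $O(Q^{n-\tau+\epsilon})$ balls of radius $O(Q^{-1-\tau})$. The Hausdorff--Cantelli lemma bounds the dimension of this part by ${n-\tau\over1+\tau}={n+1\over\tau+1}-1$.

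At a point where $\nabla^2f=0$, the finite type condition provides a partial derivative of $f$ which vanishes there and has nonzero gradient. Such points are therefore covered by countably many compact pieces of smooth hypersurfaces of $\R^m$. For each $q$, only $O(q^{m-1})$ points $\ba/q$ lie within $1/q$ of one such piece. This part thus has dimension at most ${m\over1+\tau}\le{n-\tau\over1+\tau}$, which completes the proof.

\section{References.}

\setlength{\parskip}{0.3em}

\noindent[B] V. Beresnevich, {\it Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. (2) {\bf175} (2012), 187--235.

\noindent[BLVV] V. Beresnevich, L. Lee, R. C. Vaughan, S. Velani, {\it Diophantine approximation on manifolds and lower bounds for Hausdorff dimension}, Mathematika {\bf63} (2017), 762--779.

\noindent[BY] V. Beresnevich, L. Yang, {\it Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. {\bf231} (2023), 1--30.

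\noindent[BrHS] T. D. Browning, D. R. Heath-Brown, P. Salberger, {\it Counting rational points on algebraic varieties}, Duke Math. J. {\bf132} (2006), 545--578.

\noindent[C] M. Christ, {\it Hilbert transforms along curves. I. Nilpotent groups}, Ann. of Math. (2) {\bf122} (1985), 575--596.

\noindent[vdD] L. van den Dries, {\it Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\noindent[EMM] A. Eskin, G. Margulis, S. Mozes, {\it Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) {\bf147} (1998), 93--141.

\noindent[G] M. Greenblatt, {\it Smooth and singular maximal averages over 2D hypersurfaces and associated Radon transforms}, Adv. Math. {\bf377} (2021).

\noindent[Gr] M. Gromov, {\it Entropy, homology and semialgebraic geometry}, Ast\'erisque {\bf145--146} (1987), 225--240.

\noindent[HB] D. R. Heath-Brown, {\it The density of rational points on curves and surfaces}, Ann. of Math. (2) {\bf155} (2002), 553--595.

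\noindent[Hu] J.-J. Huang, {\it The density of rational points near hypersurfaces}, Duke Math. J. {\bf169} (2020), 2045--2077.

\noindent[Hx] M. N. Huxley, {\it The rational points close to a curve}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf21} (1994), 357--375.

\noindent[KM] D. Kleinbock, G. Margulis, {\it Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. (2) {\bf148} (1998), 339--360.

\noindent[KP] K. Kurdyka, W. Paw\l ucki, {\it Subanalytic version of Whitney's extension theorem}, Studia Math. {\bf124} (1997), 269--280.

\noindent[O] S. Oh, {\it Maximal estimates for averages over degenerate hypersurfaces}, arXiv:2501.00858.

\noindent[Sa1] P. Salberger, {\it Uniform bounds for rational points on cubic hypersurfaces}, in Arithmetic and geometry, London Math. Soc. Lecture Note Ser. {\bf420}, Cambridge University Press, 2015.

\noindent[Sa2] P. Salberger, {\it Counting rational points on projective varieties}, Proc. London Math. Soc. (3) {\bf126} (2023), 1092--1133.

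\noindent[ScST] D. Schindler, R. Srivastava, N. Technau, {\it Rational points near manifolds, homogeneous dynamics, and oscillatory integrals}, preprint, 2023.

\noindent[SrT] R. Srivastava, N. Technau, {\it Density of rational points near flat/rough hypersurfaces}, preprint, 2023.

\noindent[VV] R. C. Vaughan, S. Velani, {\it Diophantine approximation on planar curves: the convergence theory}, Invent. Math. {\bf166} (2006), 103--124.

\noindent[Y] Y. Yomdin, {\it The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. {\bf264} (1983), 495--515.

\noindent[YC] Y. Yomdin, G. Comte, {\it Tame geometry with application in smooth analysis}, Lecture Notes in Math. {\bf1834}, Springer, 2004.

\end{document}
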